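\documentclass[12pt,a4paper]{amsart}

\usepackage[a4paper,hmargin=32mm]{geometry}
\usepackage{mathtools,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hec}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
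\newcommand{\one}{\mathbf{1}}
\newcommand{\bk}{\Bbbk}
\newcommand{\expr}[1]{\mathbf{#1}}
\newcommand{\cell}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\RMod}{RMod}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\des}{des}
\DeclareMathOperator*{\colim}{colim}

\title{Higher Zamolodchikov relations in the Hecke category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the three-color relation of the Hecke category begins a series of relations, one for each finite parabolic subgroup of rank at least three. For a finite Coxeter group of rank \(n\), the Hecke category is obtained from the homotopy colimit of its proper parabolic subcategories, as a module over this colimit, by freely killing one morphism. This morphism goes from the full twist to the unit and has homotopical degree \(n-3\). We deduce a description of monoidal functors from any Hecke category to \(\infty\)-categories with truncated mapping spaces. We also prove a Hom formula for the first higher syzygies. For finite groups of even rank in characteristic zero, we show that there are no further syzygies.
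\end{abstract}

\maketitle

\section{Introduction}

The Hecke category of a Coxeter system is assembled from small pieces. In the presentation of Elias and Williamson \cite{EW16}, the generators come from the finite parabolic subgroups of rank at most two, and each finite parabolic subgroup of rank three contributes one Zamolodchikov relation. The last unknown relation, that of type \(H_3\), was recently computed by Nechitailo \cite{Nec26} and by Sandvik \cite{San26}. We therefore know how to define a monoidal functor from the Hecke category to any ordinary category.

The presentation does not describe functors to dg categories or \(\infty\)-categories, where many actions of the Hecke category take place. There a relation becomes a homotopy, and one needs the relations between these homotopies, the relations between those, and so on. Tao and Travkin \cite{TT20} proved that the affine Hecke category is the homotopy colimit of its finite type parabolic subcategories. This leaves the finite types themselves untouched. For Coxeter groups and braid groups, such coherence questions are governed by the topology of the Coxeter complex, see \cite{Del97,GGM15,EW17}. For the Hecke category, the \(43424\) lower terms found in \cite{Nec26} show that this picture cannot be transferred literally. In this paper we find the higher relations in every rank.

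Let \((W,S)\) be a Coxeter system of finite rank and let \(\Hec\) be its Hecke category over a field \(\bk\), with polynomial ring \(R\). A subset \(I\subset S\) is \emph{finitary} if \(W_I\) is finite. Let \(\cF_r\) be the poset of finitary subsets with at most \(r\) elements, and put
\[
\cA_r=\colim_{I\in\cF_r}\Hec_I,\qquad \Phi\colon\cA_r\longrightarrow\Hec .
\]
The colimit is taken in graded \(\bk\)-linear additive monoidal \(\infty\)-categories. Thus \(\cA_r\) is what can be built using at most \(r\) colors at a time. The homotopy category of \(\cA_2\) is the Karoubi envelope of the pre-Hecke category of \cite{Nec26}. We write \(\sA_r\) and \(\sH\) for the presentable stable categories generated by \(\cA_r\) and \(\Hec\).

Let \(\nabla_s\) be the cone of the dot \(\one(-1)\to B_s\). If \(W\) is finite and \(w_0=s_1\cdots s_k\) is a reduced expression of its longest element, the \emph{full twist} is the Rouquier complex
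\[
P=\nabla_{s_k}\cdots\nabla_{s_1}\nabla_{s_1}\cdots\nabla_{s_k}.
\]

\begin{theoremletter}\label{th:A}
Let \(W\) be finite of rank \(n\geq3\), and put \(\sA=\sA_{n-1}\). There is a nonzero morphism
\[
Z\colon P[n-3]\longrightarrow\one
\]
in \(\sA\) such that \(\sH\) is the left \(\sA\)-module with one generator and the one relation \(Z=0\). That is, for every presentable left \(\sA\)-module \(\sN\), evaluation at \(\one\) lifts to a natural equivalence
\[
\Map_{\sA}(\sH,\sN)\simeq\{(x,h)\mid x\in\sN,\ h\text{ a null-homotopy of }Z\otimes x\}.
\]
\end{theoremletter}

We call \(Z\) the \emph{higher Zamolodchikov relation}. The degree zero term of \(P\) is the Bott--Samelson object of \(\expr p=(s_k,\dots,s_1,s_1,\dots,s_k)\). Restricting \(Z\) to this term gives a class
\[
\zeta_S\in\pi_{n-3}\Map_{\cA_{n-1}}(B_{\expr p},\one).
\]
For \(n=3\) it is an ordinary morphism of the pre-Hecke category, and it generates the same tensor ideal as the three-color relation. In an arbitrary Coxeter system we get a class \(\zeta_J\) for every finitary \(J\) with \(|J|\geq3\).

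The next theorem measures what is missed by using only \(r\) colors. Let \(\delta_u\) be the standard basis of the Hecke algebra, let \(b_s=\delta_s+v\), and let \(b_{\expr x}\) be the product of the \(b_s\) along an expression \(\expr x\). Let \((-,-)\) be the bilinear form for which the \(\delta_u\) are orthonormal. Write \(\des(u)\) for the number of right descents of \(u\).

\begin{theoremletter}\label{th:B}
Let \((W,S)\) be arbitrary, let \(r\geq3\), and let \(\expr x,\expr y\) be expressions. Put \(\pi_i=\pi_i\Hom^\bullet_{\cA_r}(B_{\expr x},B_{\expr y})\).
\begin{enumerate}
\item The functor \(\Phi\) identifies \(\pi_0\) with \(\Hom^\bullet_{\Hec}(B_{\expr x},B_{\expr y})\), and \(\pi_i=0\) for \(0<i<r-2\).
\item The left \(R\)-module \(\pi_{r-2}\) is free, possibly of infinite rank, with graded rank
\[
\sum_{u\neq1}\binom{\des(u)-1}{r}\,\bigl(b_{\expr x}\delta_u,\ b_{\expr y}\delta_u\bigr).
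\]
\item If \(W\) is finite of even rank \(r+1\) and \(\operatorname{char}\bk=0\), then \(\pi_i=0\) for all \(i>r-2\).
\end{enumerate}
\end{theoremletter}

Soergel's Hom formula says that \(\pi_0\) has graded rank \((b_{\expr x},b_{\expr y})\). When \(W\) is finite of rank \(r+1\), the sum in (2) is obtained from this polynomial by replacing \(v\) with \(v^{-1}\).

Theorem~\ref{th:A} is a statement about modules, but it leads to a presentation in the monoidal sense. Recall that a space is \(d\)-truncated if its homotopy groups vanish above degree \(d\).

\begin{corollaryletter}\label{cor:C}
Let \((W,S)\) be arbitrary and let \(d\geq0\). Let \(\cB\) be an idempotent complete graded \(\bk\)-linear additive monoidal \(\infty\)-category with \(d\)-truncated mapping spaces. A compatible family of monoidal functors \(\Hec_I\to\cB\), \(I\in\cF_{d+2}\), extends to a monoidal functor \(\Hec\to\cB\) if and only if it sends \(\zeta_J\) to zero for every finitary \(J\) with \(|J|=d+3\). In this case the space of extensions is contractible.
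\end{corollaryletter}

For \(d=0\) this is the shape of the presentation in \cite{EW16}: data in rank two and one equation in rank three. For a dg target, the hypothesis asks that \(\operatorname{Ext}^{-i}\) between the images of Bott--Samelson objects vanish for \(i>d\). The number of colors to be checked then depends only on \(d\), and not on \(W\).

The proof builds \(\sH\) as a module, adding the elements of \(W\) one at a time. Each left descent of \(w\) gives a way to construct the standard object of \(w\) from earlier objects. The comparisons between these ways form a skeleton of a simplex, and every sphere in this skeleton gives one relation. Filtering by the Bruhat order and gluing along recollements is the method of Tao and Travkin, and their colimit statement corresponds to the case in which no spheres occur. The use of descent sets follows the proof that the Davis complex is contractible \cite{Dav08}. Part (3) of Theorem~\ref{th:B} is modelled on the rational homology of the double loop space of an odd sphere, approached through the James construction \cite{Jam55}.

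We construct \(Z\) by a universal property and do not give a diagram for it. Outside the setting of Theorem~\ref{th:B}(3), we do not compute the groups \(\pi_i\) with \(i>r-2\).

Section~\ref{sec:setup} fixes notation and states the general structure theorem, which is proved in Section~\ref{sec:comp}. Theorems~\ref{th:A} and~\ref{th:B} are deduced in Section~\ref{sec:syz}, and Corollary~\ref{cor:C} in Section~\ref{sec:con}.

\section{Setup}\label{sec:setup}

\subsection{The realization and the standard objects}
Fix a balanced and Demazure surjective realization \(\mathfrak h\) over \(\bk\) whose two-color Jones--Wenzl projectors exist and are rotatable. Put \(R=\operatorname{Sym}(\mathfrak h^*)\). Let \(\Hec\) be the additive graded Karoubi envelope of the diagrammatic category, as in \cite{EW16,EW23,Nec26}. We write the tensor product as juxtaposition, the grading shift as \((1)\) and the homological shift as \([1]\). We put \(\Hom^\bullet(X,Y)=\bigoplus_j\Hom(X,Y(j))\). A basis element of degree \(j\) contributes \(v^j\) to the graded rank.

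The two dots define complexes
\begin{equation}\label{eq:rouquier}
\Delta_s=\fib\bigl(B_s\to\one(1)\bigr),\qquad \nabla_s=\cofib\bigl(\one(-1)\to B_s\bigr).
\end{equation}
For each \(w\in W\) fix a reduced expression \(w=s_1\cdots s_k\) and put
\[
\Delta_w=\Delta_{s_1}\cdots\Delta_{s_k},\qquad \nabla_w=\nabla_{s_1}\cdots\nabla_{s_k}.
\]
The product of the maps \(\Delta_s\to B_s\to\nabla_s\) is a map \(\iota_w\colon\Delta_w\to\nabla_w\). Let \(K_w\) be its fiber. We use only the following facts about \(\Hec\) and \(K^b(\Hec)\).

\begin{enumerate}
\item[(H1)] For \(I\subset S\), the full subcategory \(\Hec_I\) generated by the expressions in \(I\) is the Hecke category of \(W_I\), for the same \(\mathfrak h\).
\item[(H2)] The objects \(\Delta_s\) and \(\nabla_s\) are mutually inverse. Up to isomorphism, \(\Delta_w\) and \(\nabla_w\) do not depend on the reduced expression.
\item[(H3)] The left \(R\)-module \(\Hom^\bullet(\Delta_y,\nabla_z[i])\) is \(R\) if \(y=z\) and \(i=0\), and is zero otherwise.
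\item[(H4)] Let \(\Sigma\) be a lower ideal for the Bruhat order. The grading shifts of the \(\Delta_y\), \(y\in\Sigma\), generate the same thick subcategory as those of the \(\nabla_y\), \(y\in\Sigma\). For \(\Sigma=W_I\) this subcategory is \(K^b(\Hec_I)\). For \(\Sigma=\{y\mid y<w\}\) it contains \(K_w\).
\item[(H5)] The monoidal localization functor \(\Lambda\) sends \(\iota_w\) to a homotopy equivalence, and \(\Lambda(\one)\neq0\).
\end{enumerate}
Here (H1) follows from the double leaves basis, and (H2)--(H4) are proved in \cite[\S6]{ARV20}. Fact (H5) is immediate from the matrices of the two dots in \cite[\S2]{EW23}. For real Soergel bimodules these facts are also known independently of any presentation, see \cite{Rou06,LW14}.

\begin{lemma}\label{lem:flag}
The left \(R\)-module \(\Hom^\bullet(B_{\expr x}\Delta_u,B_{\expr y}\nabla_u[i])\) vanishes for \(i\neq0\). For \(i=0\) it is free of graded rank \((b_{\expr x}\delta_u,b_{\expr y}\delta_u)\).
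\end{lemma}

\begin{proof}
By \eqref{eq:rouquier} and (H2) there are triangles
\begin{equation}\label{eq:triangles}
\begin{aligned}
\Delta_{sy}&\to B_s\Delta_y\to\Delta_y(1) &&\text{if }sy>y,\\
\Delta_y(-1)&\to B_s\Delta_y\to\Delta_{sy} &&\text{if }sy<y.
\end{aligned}
\end{equation}
They match the formulas \(b_s\delta_y=\delta_{sy}+v^{\pm1}\delta_y\). Hence \(B_{\expr x}\Delta_u\) is an iterated extension of objects \(\Delta_z(a)\), whose multiplicities are the coefficients of \(v^a\delta_z\) in \(b_{\expr x}\delta_u\). In the same way \(B_{\expr y}\nabla_u\) is an iterated extension of objects \(\nabla_z(-a)\), with multiplicities read from \(b_{\expr y}\delta_u\). Now apply (H3).
\end{proof}

\subsection{The higher pre-Hecke categories}
From now on all limits and colimits are homotopical. We write \(\Map\) for mapping spaces and \(\Hom\) for mapping spectra. Let \(\mathbf{Add}\) be the \(\infty\)-category of small idempotent complete additive \(\infty\)-categories with an action of the category of finite-dimensional graded vector spaces. We need three standard facts. For the first two see \cite[\S\S3--4]{LMRSW} and \cite{GH15}. The third is \cite[Theorem 4.8.5.11 and Corollary 4.8.5.13]{HA}.

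\begin{enumerate}
\item[(C1)] The category \(\mathbf{Add}\) is presentably symmetric monoidal. Truncating mapping spaces at a fixed degree is a localization compatible with the tensor product.
\item[(C2)] Let \(\sD(\cC)=\operatorname{Ind}K^b(\cC)\). Then \(\sD\) is a symmetric monoidal, colimit preserving functor from \(\mathbf{Add}\) to graded \(\bk\)-linear presentable stable categories. The category \(\cC\) is a full subcategory of compact generators of \(\sD(\cC)\), and the mapping spectra between them are connective. Morphisms \(\cC\to\cC'\) are the same as morphisms \(\sD(\cC)\to\sD(\cC')\) which carry \(\cC\) into \(\cC'\).
\item[(C3)] Let \(\sC\) be a presentably monoidal category. The functor \(E\mapsto(\RMod_E(\sC),E)\), from algebras in \(\sC\) to presentable left \(\sC\)-modules with a chosen object, is fully faithful. Its right adjoint is \((\sN,x)\mapsto\underline{\End}(x)\). The functor \(E\mapsto\RMod_E(\sC)\) preserves weakly contractible colimits.
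\end{enumerate}

The \(\Hec_I\) are algebras in \(\mathbf{Add}\), and \(\cA_r\) is their colimit as algebras. By (C1), the homotopy category of \(\cA_2\) is the corresponding colimit of ordinary monoidal categories. It therefore has the universal property of the Karoubi envelope of the category defined by the one-color and two-color relations.

Fix \(r\geq2\), and write \(\cA=\cA_r\), \(\cF=\cF_r\) and
\[
\sA=\sD(\cA),\qquad \sH_I=\sD(\Hec_I),\qquad \sH=\sD(\Hec).
\]
The formulas for \(\Delta_w\), \(\nabla_w\) and \(\iota_w\) make sense in \(\sA\), and we keep the same symbols there. These objects are invertible in \(\sA\), because \(\Delta_s\) is already invertible in \(\sH_{\{s\}}\). Put
\[
P_w=\Delta_w^{-1}\nabla_w=\nabla_{s_k}\cdots\nabla_{s_1}\nabla_{s_1}\cdots\nabla_{s_k}.
\]

Call an object of \(\sA\) \emph{\(m\)-connective} if it is built from objects \(X[m]\), \(X\in\cA\), by colimits and extensions. Connectivities add under the tensor product, and \(P_w\) is \(0\)-connective. If \(M\) is \(m\)-connective and \(X\in\cA\), then \(\pi_i\Hom(X,M)=0\) for \(i<m\).

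\subsection{The higher relations}
Let \(T(L)=\bigoplus_{j\geq0}L^j\) be the free algebra on \(L\in\sA\). For an algebra \(E\) and a morphism \(z\colon L\to E\), let \(E\cell z\) be the pushout of algebras
\[
\one\xleftarrow{\ 0\ }T(L)\xrightarrow{\ z\ }E .
\]
An algebra map out of \(E\cell z\) is an algebra map \(f\) out of \(E\) together with a null-homotopy of \(fz\).

\begin{lemma}\label{lem:cell}
The algebra \(E\cell z\) has an exhaustive increasing filtration which starts with \(E\) and has subquotients \(E\,(L[1]\,E)^j\), \(j\geq0\).
\end{lemma}

\begin{proof}
Form the pushout in filtered objects, with \(E\) placed in step \(0\) and \(L\) in step \(1\). The underlying object and the associated graded object are both given by monoidal functors which preserve colimits. The map \(\gr z\) is zero, since its source and target have different weights. So the associated graded algebra is the coproduct of \(E\) and \(T(L[1])\). This is the tensor algebra over \(E\) of the bimodule \(E\,L[1]\,E\).
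\end{proof}

List the elements of \(W\) as \(y_0=1,y_1,y_2,\dots\) in order of nondecreasing length. For \(w\neq1\), let \(D(w)\) be the left descent set, and put
\[
m(w)=\binom{|D(w)|-1}{r}.
\]
All our results follow from the next statement.

\begin{theorem}\label{th:main}
There are algebras \(\one=E_0\to E_1\to\cdots\) in \(\sA\), with
\[
E_k=E_{k-1}\cell z_k\qquad\text{for some}\qquad z_k\colon P_{y_k}[r-2]^{\oplus m(y_k)}\longrightarrow E_{k-1},
\]
such that, for \(E=\colim E_k\), there is an equivalence of left \(\sA\)-modules \(\sH\simeq\RMod_E(\sA)\) which sends \(\one\) to \(E\).
\end{theorem}

Under this equivalence \(\Phi\) becomes the functor \(X\mapsto XE\). Therefore
\begin{equation}\label{eq:hom}
\Hom_{\sH}(\Phi X,\Phi Y)=\Hom_{\sA}(X,YE)\qquad\text{for all }X,Y\in\sA,
\end{equation}
and the action of \(\Phi\) on morphisms is induced by the unit \(\one\to E\).

\begin{remark}\label{rem:TT}
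Descent sets are finitary. If no finitary subset has more than \(r\) elements, then every \(m(w)\) is zero, so \(E=\one\) and \(\Phi\colon\cA_r\to\Hec\) is fully faithful. It is then an equivalence, because its image contains the Bott--Samelson objects and \(\cA_r\) is idempotent complete. This is the analogue for \(\Hec\) of the theorem of \cite{TT20}.
\end{remark}

\section{Computation}\label{sec:comp}

In this section we prove Theorem~\ref{th:main}. We do not try to describe the morphisms of \(\sA\). Instead we compute the space \(\Map_{\sA}(\sH,\sN)\) for an arbitrary presentable left \(\sA\)-module \(\sN\).

\subsection{Decomposition by parabolic subgroups}
The poset \(\cF\) has the least element \(\emptyset\), so it is weakly contractible. Apply (C3) with \(\sC=\mathbf{Add}\). A colimit of presentable categories is the limit along the right adjoints \cite[\S5.5.3]{HTT}. Hence the category of left \(\cA\)-modules is the limit of the categories of left \(\Hec_I\)-modules. In particular \(\Hec\simeq\colim_{I}\cA\otimes_{\Hec_I}\Hec\). Applying \(\sD\) gives
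\begin{equation}\label{eq:limit}
\Map_{\sA}(\sH,\sN)=\lim_{I\in\cF}\Map_{\sH_I}(\sH,\sN).
\end{equation}

For a lower ideal \(\Sigma\), let \(\sH^\Sigma\subset\sH\) be the full subcategory generated by the \(\Delta_y\), \(y\in\Sigma\), under colimits and both shifts. By the subword property \(W_I\Sigma\) is again a lower ideal. By \eqref{eq:triangles}, \(\sH^{W_I\Sigma}\) is an \(\sH_I\)-submodule of \(\sH\). Put \(\Sigma_k=\{y_0,\dots,y_k\}\) and
\[
\sM_k=\colim_{I\in\cF}\ \sA\otimes_{\sH_I}\sH^{W_I\Sigma_k}.
\]
Thus a module map \(\phi\colon\sM_k\to\sN\) is a compatible family of \(\sH_I\)-linear functors \(\phi_I\colon\sH^{W_I\Sigma_k}\to\sN\).

By (H4) we have \(\sH^{W_I}=\sH_I\). For each \(I\), the colimit over \(k\) of the \(\sH^{W_I\Sigma_k}\) is \(\sH\). Together with \eqref{eq:limit} this gives
\begin{equation}\label{eq:ends}
\sM_0\simeq\sA,\qquad \colim_k\sM_k\simeq\sH,
\end{equation}
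and the map from the first module to the second is \(\Phi\). It remains to describe the step from \(\sM_{k-1}\) to \(\sM_k\). We fix \(k\geq1\) and write
\[
w=y_k,\qquad D=D(w),\qquad \Sigma=\Sigma_{k-1},\qquad \Sigma'=\Sigma_k .
\]

\subsection{Adding one coset}
If \(I\) meets \(D\), then \(w\in W_I\Sigma\), so \(W_I\Sigma'=W_I\Sigma\). Otherwise the module grows, and the next lemma says that it grows freely. Note that \(K_w\in\sH^\Sigma\) by (H4).

\begin{lemma}\label{lem:coset}
Suppose that \(I\cap D=\emptyset\), and let \(\phi_I\colon\sH^{W_I\Sigma}\to\sN\) be \(\sH_I\)-linear. Evaluation on the morphism \(K_w\to\Delta_w\) identifies the space of \(\sH_I\)-linear extensions of \(\phi_I\) to \(\sH^{W_I\Sigma'}\) with the space of objects of \(\sN\) under \(\phi_I(K_w)\).
\end{lemma}

\begin{proof}
Write \(\sM=\sH^{W_I\Sigma}\) and \(\sM'=\sH^{W_I\Sigma'}\). The element \(w\) is minimal in \(W_Iw\). Hence this coset is disjoint from the lower ideal \(\Sigma\), and so from \(W_I\Sigma\). For \(u\in W_I\) we have \(\Delta_u\Delta_w\cong\Delta_{uw}\) and \(\nabla_u\nabla_w\cong\nabla_{uw}\). In particular \(\sM'\) is generated by \(\sM\) and \(\sH_I\Delta_w\). For compact objects \(a\in\sM\) and \(b,b'\in\sH_I\) we have
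\begin{equation}\label{eq:orth}
\begin{gathered}
\Hom(b\Delta_w,a)=0,\qquad \Hom(a,b\nabla_w)=0,\\
\Hom(b,b')\xrightarrow{\ \sim\ }\Hom(b\Delta_w,b'\Delta_w).
\end{gathered}
\end{equation}
The first line follows from (H3) and (H4). The second holds because \(\Delta_w\) is invertible.

Let \(\sM''\) be the \(\sH_I\)-module obtained from \(\sM\) by freely adjoining an object \(e\) and a morphism \(K_w\to e\). We must show that the functor \(\sM''\to\sM'\) which sends \(e\) to \(\Delta_w\) is an equivalence.

The free \(\sH_I\)-module on a morphism is the arrow category of \(\sH_I\). So \(\sM''\) is the pushout of this arrow category and \(\sM\) over \(\sH_I\), along the functors \(b\mapsto(0\to b)\) and \(b\mapsto bK_w\). Compute the pushout as the pullback along the right adjoints. We find that \(\sM''\) is the category of triples
\[
(a\in\sM,\quad b\in\sH_I,\quad bK_w\to a).
\]
An object \(a\in\sM\) corresponds to \((a,0,0)\). The object \(be\) corresponds to \((bK_w,b,\id)\), and the cofiber of \(bK_w\to be\) corresponds to \((0,b,0)\). Maps out of \(a\) are computed on the first component of a triple, and maps out of \(be\) on the second.

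Consequently the objects \(a\) and \(be\), for compact \(a\) and \(b\), are compact generators of \(\sM''\), and \(\sM\) is a full subcategory. Moreover \eqref{eq:orth} holds in \(\sM''\), with \(e\) in place of \(\Delta_w\) and \(\cofib(K_w\to e)\) in place of \(\nabla_w\). In both categories, the second vanishing identifies the maps from \(a\) to the new generator attached to \(b\) with \(\Hom(a,bK_w)\). Thus \(\sM''\to\sM'\) is fully faithful on compact generators, and it sends them to compact generators. So it is an equivalence.
\end{proof}

\subsection{The descent complex}
Let \(\cF'=\{I\in\cF\mid I\cap D\neq\emptyset\}\).

\begin{lemma}\label{lem:spheres}
The realization \(|\cF'|\) is homotopy equivalent to a wedge of \(m(w)\) spheres of dimension \(r-1\).
\end{lemma}

\begin{proof}
Since \(D\) is finitary, \(\cF'\) contains the poset of all \(J\subset D\) with \(1\leq|J|\leq r\). The map \(I\mapsto I\cap D\) is right adjoint to the inclusion, so the two posets are homotopy equivalent. The smaller one is the face poset of the \((r-1)\)-skeleton of the simplex with vertex set \(D\). Collapsing the star of one vertex leaves one sphere for each \(r\)-element subset which avoids that vertex.
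\end{proof}

Let \(x\in\sM_{k-1}\) be the image of \(\one\in\sA=\sM_0\).

\begin{proposition}\label{pro:step}
There is a morphism \(z\colon P_w[r-2]^{\oplus m(w)}\,x\to x\) in \(\sM_{k-1}\) with the following property. For every module map \(\phi\colon\sM_{k-1}\to\sN\), the space of extensions of \(\phi\) to \(\sM_k\) is naturally equivalent to the space of null-homotopies of \(\phi(z)\).
\end{proposition}

\begin{proof}
Let \(Y_I\) be the space of \(\sH_I\)-linear extensions of \(\phi_I\) to \(\sH^{W_I\Sigma'}\). These spaces form a presheaf on \(\cF\), and we have to compute its limit. Put \(Y=Y_\emptyset\). By Lemma~\ref{lem:coset}, \(Y\) is the space of objects under \(\phi_\emptyset(K_w)\), and the restriction \(Y_I\to Y\) is an equivalence for \(I\notin\cF'\). For \(I\in\cF'\) the space \(Y_I\) is contractible. The restrictions for these \(I\) therefore define a map
\[
\sigma\colon|\cF'|\longrightarrow Y .
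\]

Let \(\underline Y\) be the constant presheaf and let \(j\colon\cF'\to\cF\) be the inclusion. The subposet \(\cF'\) is upward closed, so a right Kan extension \(j_*G\) is contractible at every \(I\notin\cF'\). Checking at each \(I\), we see that
\[
Y_\bullet\simeq\underline Y\times_{j_*j^*\underline Y}j_*j^*Y_\bullet .
\]
Pass to limits and use that \(|\cF|\) is contractible. Then \(\lim Y_I\) is the fiber of \(Y\to\Map(|\cF'|,Y)\) over \(\sigma\). Once a base point of \(|\cF'|\) is chosen, this is the space of pointed null-homotopies of \(\sigma\).

Let \(w=s_1\cdots s_l\) be the fixed reduced expression, and take \(\{s_1\}\) as the base point. Its image under \(\sigma\) is the first map in the cofiber sequence
\[
\phi_\emptyset(K_w)\longrightarrow\phi_{\{s_1\}}(\Delta_w)\longrightarrow\phi_{\{s_1\}}(\nabla_w).
\]
By linearity \(\phi_{\{s_1\}}(\Delta_w)\simeq\Delta_{s_1}\phi_\emptyset(\Delta_{s_2}\cdots\Delta_{s_l})\). Repeating this with \(s_2,\dots,s_l\) identifies the middle term with \(\Delta_w\phi(x)\). Likewise the last term is \(\nabla_w\phi(x)\).

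The loop space \(\Omega Y\) consists of the automorphisms of \(\Delta_w\phi(x)\) under \(\phi_\emptyset(K_w)\). Subtracting the identity turns an endomorphism under \(\phi_\emptyset(K_w)\) into a map out of the cofiber. This identifies \(\Omega Y\) with a union of components of
\[
\Map\bigl(\nabla_w\phi(x),\Delta_w\phi(x)\bigr)=\Map\bigl(P_w\phi(x),\phi(x)\bigr),
\]
and it sends the constant loop to zero.

Now use Lemma~\ref{lem:spheres}. Since \(r\geq2\), a pointed map \(S^{r-1}\to Y\) is a pointed map \(S^{r-2}\to\Omega Y\). It thus gives a morphism \(P_w[r-2]\phi(x)\to\phi(x)\), and the two have the same space of null-homotopies. The \(m(w)\) spheres together give a morphism \(P_w[r-2]^{\oplus m(w)}\phi(x)\to\phi(x)\).

Every step commutes with module maps out of \(\sN\). So this morphism is \(\phi(z)\), where \(z\) is the morphism obtained for \(\sN=\sM_{k-1}\) and \(\phi=\id\).
\end{proof}

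\subsection{Ascending induction on length}
We now prove Theorem~\ref{th:main}. We show by induction that \((\sM_k,x)\simeq(\RMod_{E_k}(\sA),E_k)\). For \(k=0\) this is \eqref{eq:ends}.

Assume the statement for \(k-1\). Then \(\underline{\End}(x)=E_{k-1}\) in \(\sM_{k-1}\). The morphism \(z\) of Proposition~\ref{pro:step} is therefore adjoint to a morphism
\[
z_k\colon P_w[r-2]^{\oplus m(w)}\longrightarrow E_{k-1}.
\]
By (C3) and Proposition~\ref{pro:step}, a module map \(\sM_k\to\sN\) consists of an object \(x'\in\sN\), an algebra map \(f\colon E_{k-1}\to\underline{\End}(x')\), and a null-homotopy of \(fz_k\). The last two items form an algebra map \(E_{k-1}\cell z_k\to\underline{\End}(x')\). By (C3) again, \(\sM_k\simeq\RMod_{E_k}(\sA)\), compatibly with the maps from \(\sM_{k-1}\). Passing to the colimit in \eqref{eq:ends} finishes the proof. \qed

\section{The syzygies}\label{sec:syz}

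Fix expressions \(\expr x,\expr y\). For \(M\in\sA\) put
\[
G(M)=\Hom^\bullet_{\sA}(B_{\expr x},B_{\expr y}M).
\]
This is a module over \(R\), acting on the left of \(B_{\expr x}\). The functor \(G\) preserves colimits and connectivity. By \eqref{eq:hom},
\[
G(ME)=\Hom^\bullet_{\sH}(B_{\expr x},B_{\expr y}\Phi(M)).
\]
We write \(E/\one\) for the cofiber of the unit. Since \(G(E)\) is concentrated in degree zero, the long exact sequence of \(\one\to E\to E/\one\) gives
\begin{equation}\label{eq:les}
\ker\bigl(\pi_iG(\one)\xrightarrow{\Phi}\pi_iG(E)\bigr)\cong\pi_{i+1}G(E/\one)\qquad(i\geq0).
\end{equation}
By (H2), \(\Phi(P_w)\cong\nabla_{w^{-1}}\nabla_w\), and the inverse of \(\nabla_w\) is \(\Delta_{w^{-1}}\). So Lemma~\ref{lem:flag} shows that
\begin{equation}\label{eq:twist}
\begin{gathered}
G(P_wE)=\Hom^\bullet_{\sH}(B_{\expr x}\Delta_{w^{-1}},B_{\expr y}\nabla_{w^{-1}})\ \text{ is concentrated in degree zero,}\\
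\text{and is free of graded rank }(b_{\expr x}\delta_{w^{-1}},b_{\expr y}\delta_{w^{-1}}).
\end{gathered}
\end{equation}

\subsection{Proof of Theorem~\ref{th:A}}\label{ss:A}
Let \(W\) be finite of rank \(n\) and let \(r=n-1\). Only \(w_0\) has more than \(r\) descents, and \(m(w_0)=1\). So Theorem~\ref{th:main} provides a single morphism \(Z\colon P[n-3]\to\one\), and \(E=\one\cell Z\). The universal property in Theorem~\ref{th:A} now follows from (C3). In particular \(\Phi(Z)\) is null.

Put \(V=P[n-2]\). By Lemma~\ref{lem:cell}, \(E\) is filtered with subquotients \(V^j\), \(j\geq0\). The first step above \(\one\) is \(C=\cofib(Z)\). Since \(\Phi\) is monoidal and \(\Phi(Z)\) is null, \(\Phi(E)\simeq T(\Phi V)\). Hence
\[
G\bigl((E/\one)E\bigr)\simeq\bigoplus_{j\geq1}G(V^jE),\qquad \pi_{n-2}G\bigl((E/\one)E\bigr)\cong\pi_0G(PE).
\]
The map \(E/\one\to(E/\one)E\) has a \((2n-4)\)-connective cofiber, and \(2n-4>n-2\). So the group \eqref{eq:les} with \(i=n-3\) surjects onto \(\pi_0G(PE)\). For empty \(\expr x\) and \(\expr y\) the latter is \(R\), by \eqref{eq:twist}. Thus \(E\neq\one\oplus V\oplus\cdots\) with \(Z\) null, as the following argument shows more precisely.

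The composite \(B_{\expr p}[n-2]\to V\to E/\one\) has an \((n-1)\)-connective cofiber, so it is surjective on \(\pi_{n-2}G\). By \eqref{eq:les}, every element of the kernel of \(\Phi\) on \(\pi_{n-3}G(\one)\) has the form
\begin{equation}\label{eq:generate}
(\id_{B_{\expr y}}\otimes\zeta_S)\circ f,\qquad f\in\pi_0\Hom^\bullet_{\cA}(B_{\expr x},B_{\expr y}B_{\expr p}).
\end{equation}
We have just seen that this kernel is nonzero for empty \(\expr x\) and \(\expr y\). Therefore \(\zeta_S\neq0\) and \(Z\neq0\). \qed

\subsection{The first syzygies}
We prove parts (1) and (2) of Theorem~\ref{th:B}. Now \(W\) is arbitrary and \(r\geq3\). Put
\[
U_k=P_{y_k}[r-1]^{\oplus m(y_k)}.
\]
By Lemma~\ref{lem:cell} and induction, each \(E_k/\one\) is \((r-1)\)-connective. Hence so is \(E/\one\). The long exact sequence then gives part (1).

By Lemma~\ref{lem:cell} again, the composite
\[
U_k\longrightarrow E_{k-1}U_kE_{k-1}\longrightarrow E_k/E_{k-1}
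\]
has a \((2r-2)\)-connective cofiber, and \(2r-2\geq r+1\). By \eqref{eq:twist}, \(G(U_kE)\) is concentrated in degree \(r-1\). It follows that
\[
\pi_{r-1}G\bigl((E_k/E_{k-1})E\bigr)\cong\pi_{r-1}G(U_kE),\qquad \pi_rG\bigl((E_k/E_{k-1})E\bigr)=0 .
\]
The second equality makes the connecting maps vanish. So \(\pi_{r-1}G((E/\one)E)\) has an exhaustive filtration whose subquotients are the free modules \(\pi_{r-1}G(U_kE)\). It is therefore isomorphic to their direct sum.

Finally, the map \(E/\one\to(E/\one)E\) has a \((2r-2)\)-connective cofiber, so it induces an isomorphism on \(\pi_{r-1}G\). By \eqref{eq:les},
\[
\pi_{r-2}G(\one)\cong\bigoplus_{w\neq1}\pi_0G(P_wE)^{\oplus m(w)}.
\]
Part (2) follows from \eqref{eq:twist} on substituting \(u=w^{-1}\). \qed

\subsection{Even rank}
We return to the notation of Subsection~\ref{ss:A}, now with \(n\geq4\), and put \(L=P[n-3]\). We identify \(LP\) and \(PL\) by moving the shift.

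\begin{lemma}\label{lem:central}
The morphisms \(Z\otimes\id_P\) and \(\id_P\otimes Z\) from \(PL\) to \(P\) are homotopic.
\end{lemma}

\begin{proof}
Since \(\Phi(Z\otimes\id_P)\) is null, \eqref{eq:hom} shows that \(Z\otimes\id_P\) becomes null after composing with \(P\to PE\). The object \(E/C\) is filtered by the \(V^j\) with \(j\geq2\), and
\[
\Hom(PL,PV^j)=\Hom(\one,V^{j-1})[1]
\]
is \((n-1)\)-connective. Hence \(\pi_0\Hom(PL,PC)\to\pi_0\Hom(PL,PE)\) is injective. So \(Z\otimes\id_P\) is already null in \(PC=\cofib(\id_P\otimes Z)\), and it factors through \(\id_P\otimes Z\). The object \(PL\) is invertible, so Theorem~\ref{th:B}(1) gives \(\pi_0\End(PL)=\bk\) in internal degree zero. Thus
\[
Z\otimes\id_P=\epsilon\,(\id_P\otimes Z)\qquad\text{for some }\epsilon\in\bk .
\]

Let \(\eta\colon\one\to P\) be the morphism obtained from \(\iota_{w_0}\). By the interchange law, both \(Z\otimes\id_P\) and \(\id_P\otimes Z\) send \(\eta\otimes\eta\) to the same class
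\[
\eta\circ Z\circ\eta\in\pi_{n-3}\Hom(\one,P).
\]
It remains to see that this class is nonzero, for then \(\epsilon=1\).

By (H5), \(\eta\otimes\eta\) is nonzero. So it suffices to show that \(\id_P\otimes Z\) is injective on \(\pi_{n-3}\Hom(\one,-)\). This holds if \(\pi_{n-2}\Hom(\one,PC)=0\). As \(E/C\) is \((2n-4)\)-connective and \(2n-4\geq n\), this group embeds in \(\pi_{n-2}\Hom(\one,PE)\). The latter vanishes by \eqref{eq:twist}.
\end{proof}

The next proposition imitates the derivative \(t^j\mapsto jt^{j-1}\) on a polynomial ring.

\begin{proposition}\label{pro:even}
If \(n\) is even and \(\operatorname{char}\bk=0\), then \(E/\one\simeq VE\).
\end{proposition}

\begin{proof}
We work in filtered objects, as in Lemma~\ref{lem:cell}, with \(L\) and \(V\) placed in step \(1\). Then \(\gr C=\one\oplus V\) and \(\gr E=T(V)\). By the definition of \(\one\cell Z\), a left \(E\)-module structure on a filtered object \(M\) is the same as a map \(a\colon CM\to M\) which extends the identity of \(M\). The induced \(T(V)\)-module structure on \(\gr M\) is determined by the component \(V\gr M\to\gr M\) of \(\gr a\). We call this component the symbol of \(a\).

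The regular module is given by a map \(a_1\colon CE\to E\). Its symbol consists of the identity maps \(V\,V^j\to V^{j+1}\).

Lemma~\ref{lem:central} gives an equivalence \(CV\simeq VC\) under \(V\). On the quotient \(VV=PP\otimes S^{n-2}\otimes S^{n-2}\) it acts by interchanging the two spheres. This map is the identity, since \(n\) is even. Hence the symbol of
\[
a_2\colon CVE\simeq VCE\xrightarrow{\ \id\otimes a_1\ }VE
\]
also consists of identity maps.

Let \(q\colon CE\to(C/\one)E=VE\) be the projection. Give \(M=E\oplus VE\) the module structure
\[
a=\begin{pmatrix}a_1&0\\ q&a_2\end{pmatrix},\qquad\text{with symbol}\qquad\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
Acting on the unit of the first summand and projecting to the second summand gives a filtered map \(\partial\colon E\to VE\). For \(j\geq1\), the map \(\gr^j\partial\colon V^j\to V\,V^{j-1}\) is the lower left entry of the \(j\)-th power of the symbol. So it is multiplication by \(j\), which is invertible. Step \(0\) of \(E\) is \(\one\), and step \(0\) of \(VE\) is zero. Hence \(\partial\) induces an equivalence \(E/\one\to VE\).
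\end{proof}

By Proposition~\ref{pro:even} and \eqref{eq:twist}, \(G(E/\one)\simeq G(PE)[n-2]\) is concentrated in degree \(n-2\). By \eqref{eq:les}, \(\pi_iG(\one)=0\) unless \(i=0\) or \(i=n-3\). This proves part (3) of Theorem~\ref{th:B}. \qed

\begin{example}
Take \(W\) of type \(H_4\) over \(\mathbb R\) and \(r=3\). Every morphism space of \(\cA_3\) has homotopy only in degrees \(0\) and \(1\). For \(\End^\bullet(B_s)\), the group \(\pi_0\) has graded rank \(1+v^2\) and the group \(\pi_1\) has graded rank \(1+v^{-2}\).

Now take \(W=S_6\) and \(r=3\). There are \(57\) permutations with four descents and one with five. So \(\pi_1\End^\bullet(\one)\) is free of rank \(57+4=61\). This is the third Betti number of the \(3\)-skeleton of the five-dimensional permutohedron, which has \(62\) facets.
\end{example}

\section{Consequences for presentations}\label{sec:con}

\subsection{Monoidal functors}
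We prove Corollary~\ref{cor:C}. The main case is that of a finite group.

\begin{proposition}\label{pro:extend}
Let \(W\) be finite of rank \(n\geq d+3\), put \(\cA=\cA_{n-1}\), and let \(\cB\) be as in Corollary~\ref{cor:C}. Let \(F\colon\cA\to\cB\) be a monoidal functor. The space of monoidal extensions of \(F\) to \(\Hec\) is contractible if \(F(\zeta_S)=0\), and is empty otherwise.
\end{proposition}

\begin{proof}
Since \(\Phi(\zeta_S)=0\), the condition is necessary. Assume that it holds.

Let \(\cN\) be a left \(\cB\)-module in \(\mathbf{Add}\) with \(d\)-truncated mapping spaces, viewed as an \(\cA\)-module through \(F\). Let \(x\in\cN\). The cofiber \(Q\) of \(B_{\expr p}\to P\) is a finite extension of objects \(X[j]\) with \(X\in\cA\) and \(j\geq1\). So in \(\sD(\cN)\) we have
\[
\pi_i\Hom(Qx,x)=0\quad\text{for }i\geq d,\qquad \pi_i\Hom(Px,x)=0\quad\text{for }i>d .
\]
As \(n-3\geq d\), the first equality shows that restriction to \(B_{\expr p}x\) is injective on \(\pi_{n-3}\Hom(Px,x)\). Hence \(Z\otimes x\) is null. Its null-homotopies form a torsor under \(\Map(P[n-2]x,x)\), which is contractible by the second equality.

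By Theorem~\ref{th:A} and (C2), evaluation at \(\one\) now identifies \(\Map_{\cA}(\Hec,\cN)\) with the space of objects of \(\cN\). Apply this to \(\cN=\cB\) and to the arrow category of \(\cB\). We conclude that
\begin{equation}\label{eq:coind}
\Fun_{\cA}(\Hec,\cB)\longrightarrow\cB
\end{equation}
is an equivalence of categories.

A monoidal functor \(\Hec\to\cB\) is the same as an \((\Hec,\cB)\)-bimodule structure on the right \(\cB\)-module \(\cB\). So an extension of \(F\) is an \((\Hec,\cB)\)-bimodule \(\cN'\) together with an equivalence of \((\cA,\cB)\)-bimodules \(\cN'\to\cB\). Restriction from \(\Hec\) to \(\cA\) has the right adjoint \(\Fun_{\cA}(\Hec,-)\), and its counit at \(\cB\) is \eqref{eq:coind}. An extension is therefore an \((\Hec,\cB)\)-bimodule together with an equivalence to \(\Fun_{\cA}(\Hec,\cB)\). Such pairs form a contractible space.
\end{proof}

Now let \(W\) be arbitrary. Let \(X_n\) be the space of monoidal functors \(\cA_n\to\cB\), that is, of compatible families indexed by \(\cF_n\). The poset \(\cF_n\) is obtained from \(\cF_{n-1}\) by adding the pairwise incomparable maximal elements \(J\) with \(|J|=n\). So a fiber of \(X_n\to X_{n-1}\) is the product, over these \(J\), of the spaces of extensions from \(\colim_{I\subsetneq J}\Hec_I\) to \(\Hec_J\).

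By (H1), Proposition~\ref{pro:extend} applies to each factor. For \(n=d+3\), the fiber is contractible if all the \(\zeta_J\) map to zero, and is empty otherwise. For \(n>d+3\), the image of \(\zeta_J\) lies in a vanishing homotopy group, so \(X_n\to X_{n-1}\) is an equivalence. Finally \(\cA_n\simeq\Hec\) for large \(n\), by Remark~\ref{rem:TT}. This proves Corollary~\ref{cor:C}. \qed

\begin{remark}
The condition in Corollary~\ref{cor:C} cannot be omitted for any \(d\). Let \(W\) be finite of rank \(d+3\), and let \(\cB\) be the \(d\)-truncation of \(\cA_{d+2}\). By Subsection~\ref{ss:A}, \(\zeta_S\) is nonzero in \(\cB\). So the tautological family does not extend to \(\Hec\).
\end{remark}

\subsection{The three-color relation}
Let \(W\) be finite of rank three, for instance of type \(H_3\). By \eqref{eq:generate}, the kernel of the functor from the pre-Hecke category to \(\Hec\) is generated by the single morphism \(\zeta_S\). More precisely, every element of the kernel is obtained by applying \(\zeta_S\) once, at the right edge of a diagram. In type \(H_3\), the relation computed in \cite{Nec26} generates the same kernel. The construction of \(\zeta_S\) does not depend on the type and involves no choice of lower terms. It comes from the triangle formed by the three descents of \(w_0\), and the higher relations come in the same way from the boundaries of larger simplices.

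\end{document}
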